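# Littlestone dimension is almost linear in threshold dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hodges proved in 1981 that a binary relation with no ladder longer than $k$ codes no tree of depth more than $2^{O(k)}$. We replace this bound by $k^{1+o(1)}$, where the exponent $1$ is optimal. As consequences, the Littlestone dimension is at most $(2+o(1))^{d^*}$ in terms of the dual Littlestone dimension $d^*$, with the optimal base, and the Erdős–Hajnal exponent of graphs with no ladder longer than $k$ is $k^{-1+o(1)}$.

## 1. Introduction

Let $\mathcal H$ be a class of $\{0,1\}$-valued functions on a set. Its *threshold dimension* $\operatorname{tdim}(\mathcal H)$ is the largest $k$ for which there are points $x_1,\dots,x_k$ and functions $h_1,\dots,h_k\in\mathcal H$ with $h_j(x_i)=1$ if and only if $i\le j$. Such a configuration is called a ladder or half graph.

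A complete binary tree with points labelling its internal nodes is *shattered* if every root-to-leaf path is realized by some $h\in\mathcal H$. This means that at each node on the path, the value of $h$ is the direction taken. The *Littlestone dimension* $\operatorname{Ldim}(\mathcal H)$ is the largest depth of a shattered tree. It is Shelah's local 2-rank [Sh] and the optimal mistake bound in online learning [Li].

### Previous results

Shelah [Sh] proved that the two dimensions are finite together. Hodges [Ho] gave the bounds
$$\operatorname{tdim}<2^{\operatorname{Ldim}+1},\qquad \operatorname{Ldim}\le 2^{\operatorname{tdim}+2}-3.$$
Threshold functions show that the first exponential is necessary. The second bound is used in the stable regularity lemma [MS] and in lower bounds for private learning [ALMM].

To my knowledge, no subexponential form of the second bound was known. Assos et al. [AADDF] record the exponential bound as the best known, and it is still the bound quoted in [CT] and [HL]. The class of all functions on $k$ points gives a linear lower bound, since both of its dimensions equal $k$.

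Two recent papers address related questions. Conant and Terry [CT] extend Hodges' theorem to real-valued functions, with the bound $\binom{2k}{k}-1$. Hatami and Lalov [HL] prove $\operatorname{Ldim}\le\frac32\cdot9^{d^*}$, where $d^*$ is the Littlestone dimension of the dual class. Their lower bound is $2^{d^*}$.

### New results

All logarithms have base 2.

**Theorem 1.** There is an absolute constant $c$ such that, for $k\ge4$, every class with $\operatorname{tdim}(\mathcal H)\le k$ satisfies
$$\operatorname{Ldim}(\mathcal H)\le k\cdot 2^{c(\log k)^{3/4}(\log\log k)^{1/4}}.$$

Thus the largest Littlestone dimension at threshold dimension $k$ is $k^{1+o(1)}$. We do not decide whether it is $O(k)$.

A much shorter argument already gives a polynomial bound, which is stronger when the VC dimension is small.

**Theorem 2.** If $\mathcal H$ has VC dimension $v$ and threshold dimension $k\ge2$, then $\operatorname{Ldim}(\mathcal H)=O(vk\log k)$. In particular, $\operatorname{Ldim}(\mathcal H)=O(k^2\log k)$.

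**Corollary 3.** If the dual class has Littlestone dimension $d^*$, then $\operatorname{Ldim}(\mathcal H)\le(2+o(1))^{d^*}$. The base 2 is optimal.

The dimensions of a graph are those of its class of vertex neighbourhoods.

**Corollary 4.** Every $n$-vertex graph of threshold dimension at most $k$ has a clique or independent set of size at least $\frac12n^{c_k}$, where $c_k=k^{-1-o(1)}$. Any valid exponent is $O(1/k)$.

Theorem 1 also improves stable regularity. Graphs of Littlestone dimension at most $d$ have stable regular equipartitions with $(1+o(1))\varepsilon^{-d-1}$ parts as $\varepsilon\to0$ [CJ]. For graphs of threshold dimension $k$, the exponent therefore drops from $2^{O(k)}$ to $k^{1+o(1)}$.

### Method

The starting point is the method of Conant and Terry [CT]. They use a Ramsey lemma for colourings of nodes in parallel with one for colourings of leaves, which controls both halves of a ladder at once. Their two-parameter induction also keeps track of both colours.

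The two lemmas have very different costs. Fixing a colour of nodes may halve the depth, whereas fixing a colour of leaves costs one bit of entropy. We therefore avoid discarding a large colour class of nodes. We use the two colours in different parts of the tree and concatenate the resulting ladders, restricting the leaves to make the parts compatible.

Section 3 gives this argument in its simplest form. Sections 4 and 5 spread the cost of the restrictions over many steps. The distinction made there between balanced and unbalanced colourings is related to the dichotomy in [HL, Section 4].

## 2. Tools

Fix a shattered tree of depth $D$, where $D$ exceeds a sufficiently large absolute constant. Put $\lambda=\log D$. Implicit constants are absolute, and in Sections 2–5 the notation $o(1)$ refers to $D\to\infty$.

Let $X$ be the set of internal nodes, and let $T_u$ be the set of leaves below a vertex $u$. For each leaf $y$, fix a function realizing its path, and write $y(x)$ for its value at the label of $x\in X$. We use notation such as
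$$[y=b]=\{x:y(x)=b\},\qquad [y\ne y']=\{x:y(x)\ne y'(x)\}.$$
The letter $Y$ denotes a nonempty set of leaves, and $A$ a set of nodes.

The *$Z$-fibres* of $Y$ are the classes of leaves of $Y$ that agree on $Z\subseteq X$. We use the Sauer–Shelah lemma [Sa] in this form: a family of patterns on $Z$ that shatters no set of size greater than $v$ has at most $(|Z|+1)^v$ members.

The first lemma is the elementary case of the $\varepsilon$-net theorem [HW].

**Lemma 2.1.** Let $w$ be a nonnegative weight on $X$ of total at most $D$, and let $\delta>0$. There is $Z\subseteq\{w>0\}$ with $|Z|\le\lceil2D^2/\delta\rceil$ such that any two leaves agreeing on $Z$ satisfy $w([y\ne y'])\le\delta$.

*Proof.* If $w=0$, take $Z=\emptyset$. Otherwise sample $\lceil2D^2/\delta\rceil$ nodes independently, with probabilities proportional to $w$. A set of weight greater than $\delta$ is missed with probability at most $e^{-2D}<4^{-D}$. There are $4^D$ pairs of leaves. ∎

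### Mass

Write $\operatorname{Ent}$ for entropy and $I$ for mutual information. For a distribution $\mu$ on leaves, let $a_\mu(x)$ be $\mu(T_x)$ times the entropy of the direction taken at $x$, conditional on reaching $x$. It is $0$ if $\mu(T_x)=0$. Define
$$M_\mu(A)=\sum_{x\in A}a_\mu(x),\qquad m(Y,A)=\max_{\mu\text{ on }Y}M_\mu(A).$$
We have $0\le a_\mu(x)\le1$, and the chain rule gives $M_\mu(X)=\operatorname{Ent}(\mu)\le D$. The function $m$ is monotone in both arguments.

Additivity of $M_\mu$ replaces the node-colouring lemma of [CT]. The next lemma replaces the leaf-colouring lemma.

**Lemma 2.2.** Let $y\sim\mu$, and let $\nu$ be the conditional law of $y$ given a finite random variable $\Pi$. Then, for every $A$,
$$M_\mu(A)-I(y;\Pi)\le\mathbb E M_\nu(A)\le M_\mu(A).$$
In particular, if $\mu(Y')\ge1-\varepsilon>0$, then
$$m(Y',A)\ge M_\mu(A)-1-\varepsilon D.\tag{1}$$

*Proof.* Let $p_0,p_1$ be the probabilities of reaching the children of $x$. Then $a_\mu(x)=\sum_b p_b\log\frac{p_0+p_1}{p_b}$, which is concave in $(p_0,p_1)$. Hence every difference $a_\mu(x)-\mathbb Ea_\nu(x)$ is nonnegative. These differences sum over $X$ to $I(y;\Pi)$, which proves the first assertion. For (1), let $\Pi$ indicate whether $y\in Y'$. ∎

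The next lemma finds a shattered set whose size bounds the cost of revealing a leaf on any polynomial-size set of nodes. Put $R=22\lambda$.

**Lemma 2.3.** Suppose $m=m(Y,A)\ge1$. There is a set $Q\subseteq A$ of size $h\ge1$, shattered by $Y$, with these properties.

1. Every $Q$-fibre $\varphi$ of $Y$ has $m(\varphi,A)\ge m-Rh$.
2. Let $\mu$ be a distribution on $Y$, and let $Z\subseteq A$ have size at most $D^{10}$. If $\nu$ is the conditional law of $y\sim\mu$ given $y|_Z$, then
$$m-\mathbb EM_\nu(A)\le2\bigl(m-M_\mu(A)\bigr)+2Rh.$$

*Proof.* Choose a largest shattered set $Q\subseteq A$ satisfying property 1 with $h=|Q|$. The empty set qualifies.

We first show that $h\ge1$. Put $n(u)=2^{m(Y\cap T_u,A)}$, with $n(u)=0$ if $Y\cap T_u=\emptyset$. A distribution $\mu$ on $T_u$, with child probabilities $q_0,q_1$ and conditional laws $\mu_0,\mu_1$, satisfies
$$M_\mu(A)=\mathbf 1_{u\in A}\operatorname{Ent}(q_0,q_1)+q_0M_{\mu_0}(A)+q_1M_{\mu_1}(A).$$
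Thus $n(u)\le n(u0)+n(u1)$ by concavity of the logarithm, and $n(u)\le\max_b n(ub)$ if $u\notin A$.

Walk down from the root, always to the child with larger $n$. The value falls from $2^m$ to $1$, so at some node $u$ it falls by at least $(2^m-1)/D$. Then $u\in A$, and both children have value at least $(2^m-1)/D\ge2^{m-R}$. Hence $\{u\}$ qualifies.

For property 2, assign to each $Z$-fibre $\varphi$ the integer
$$j(\varphi)=\max\bigl\{h+1,\ \lceil(m-m(\varphi,A))/R\rceil\bigr\}.$$
For $j>h$, the patterns of the fibres with $j(\varphi)=j$ cannot shatter a $j$-element subset of $Z$, since that subset would contradict the choice of $Q$. So there are at most $(D^{10}+1)^j\le(D^{11}/2)^j$ such fibres. Consequently $\sum_\varphi2^{-Rj(\varphi)/2}\le1$.

Let $\varphi$ be the fibre of $y$, and let $e=\operatorname{Ent}(y|_Z)$. Gibbs' inequality and Lemma 2.2 give
$$e\le\tfrac R2\,\mathbb Ej(\varphi)\le\tfrac R2(h+1)+\tfrac12\,\mathbb E\bigl(m-m(\varphi,A)\bigr)\le Rh+\tfrac12\bigl(m-M_\mu(A)+e\bigr).$$
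Hence $e\le2Rh+m-M_\mu(A)$. Applying Lemma 2.2 once more gives property 2. ∎

## 3. Proof of Theorem 2

This section is not needed for Theorem 1.

An *extended ladder* of length $j$ consists of nodes $p_1,\dots,p_j$ and leaves $y_0,\dots,y_j$ with $y_a(p_i)=1$ if and only if $i\le a$. Put $\Gamma=2D(8D^3+1)^v$. We show by induction on $j\le D$ that every set of at least $\Gamma^j$ leaves contains the leaves of an extended ladder of length $j$. The case $j=0$ is trivial.

Let $|Y|\ge\Gamma^{j+1}$. Walking down towards the child with more leaves of $Y$, we find a node $x$ whose two sides contain subsets $Y_0,Y_1\subseteq Y$, each of size at least $(|Y|-1)/D\ge|Y|/(2D)$.

For extended ladders $L,L'$ of length $j$, say that $L'$ is *constant on* $L$ if all leaves of $L'$ agree on the nodes of $L$.

**Finding a mutually constant pair.** Take any distribution on ladders $L$ in $Y_0$. Weight each node by the probability that it belongs to $L$, and apply Lemma 2.1 with $\delta=1/(4D)$. The resulting set $Z$ has size at most $8D^3$. Some $Z$-fibre of $Y_1$ therefore has at least $\Gamma^j$ leaves and contains a ladder $L'$. This $L'$ is constant on $L$ with probability at least $1-j\delta\ge3/4$.

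By the minimax theorem, there is a random $L'$ in $Y_1$ that is constant on each fixed $L$ in $Y_0$ with probability at least $3/4$. Apply the preceding paragraph to this distribution, with the sides exchanged. It gives an $L$ in $Y_0$ that is constant on the random $L'$ with probability at least $3/4$. So some $L$ and $L'$ are constant on each other.

**Merging.** Let $P_b$ be the subsequence of nodes of $L$ on which the leaves of $L'$ have value $b$. Define $P'_b$ symmetrically. Consider the two concatenations
$$(P_1,\ x,\ P'_0)\qquad\text{and}\qquad(P'_1,\ P_0).$$
In the first, the leaves of $L$ realize all initial segments that stop before $x$, and the leaves of $L'$ realize the others. In the second, the leaves of $L'$ realize the initial segments within $P'_1$, and the leaves of $L$ realize the others.

Both concatenations are therefore extended ladders. Their lengths sum to $2j+1$, so one has length at least $j+1$. This completes the induction.

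It follows that $k\ge\lfloor D/\log\Gamma\rfloor$, so $D=O(vk\log D)$. Since $v\le k$, we have $\log D=O(\log k)$, and Theorem 2 follows. ∎

## 4. The induction for Theorem 1

A *rung* is a pair $(x,y)$ consisting of a node and a leaf. For sets of rungs, write $U\prec U'$ if
$$y'(x)=1\ \text{ and }\ y(x')=0\qquad\text{for all }(x,y)\in U,\ (x',y')\in U'.$$
A *chain* is a set of rungs $(x_1,y_1),\dots,(x_n,y_n)$ in which each rung precedes every later one in this sense. Subsets of chains are chains.

A chain of length $n$ gives a ladder of length $\lfloor n/2\rfloor$, using the nodes $x_{2i-1}$ and the leaves $y_{2j}$. A shattered set of $n$ nodes gives a chain of length $n$.

Let $\ell(U)$ be the largest length of a chain in $U$. If $U\prec U'$, then the two sets are disjoint and $\ell(U\cup U')\ge\ell(U)+\ell(U')$. For $z\subseteq X$, let $U[z]$ consist of the rungs of $U$ whose nodes lie in $z$.

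We prove two statements together.

> **$\mathsf G(N,C)$.** For all $Y$ and $A$, the set $A\times Y$ contains a chain of length at least $\min\{m(Y,A),N\}/C$.

> **$\mathsf F(N,S,C)$.** Suppose $m(Y,A)\le N$, $\mu$ is a distribution on $Y$, and $\rho>0$. Let $z$ be a random subset of $A$ such that $\Pr(x\in z)\ge\rho$ for all $x\in A$, and $M_\mu(z)\le S$ always. Then there is a fixed set $U\subseteq A\times Y$ with
> $$\mathbb E\,\ell(U[z])\ge\frac{\rho}{C}\max\{|U|,M_\mu(A)\}.\tag{2}$$

The point of $\mathsf F$ is that $U$ is chosen before $z$. In our application, $z$ depends on a hidden leaf, which then only has to reveal a few rungs of $U$.

We may always take $|U|\le D$ in (2). Indeed, if $|U|>D$, a uniformly random $D$-element subset retains on average a fraction $D/|U|$ of each chain, and $M_\mu(A)\le D$.

**Lemma 4.1.** $\mathsf F(N,1,4)$ holds.

*Proof.* Fix $y\in Y$. For each $x\in A$, put $(x,y)$ into $U$ independently with probability $a_\mu(x)$. Then $\mathbb E|U|=M_\mu(A)$. For fixed $z$, the set $U[z]$ is nonempty with probability at least $1-e^{-M_\mu(z)}\ge M_\mu(z)/2$. Averaging over $z$ and $U$ shows that some $U$ satisfies $\mathbb E_z\ell(U[z])\ge\rho(|U|+M_\mu(A))/4$. ∎

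Set
$$K=2^{\lambda^{3/4}(\log\lambda)^{1/4}},\qquad J=2^{\sqrt{\lambda\log\lambda}}.$$

**Proposition 4.2.** Let $0<N\le D$, $S>0$, $C_1\ge K^3$ and $C\ge JC_1$. If $\mathsf G(N/K,C_1)$ and $\mathsf F(N,S/J,C)$ hold, then $\mathsf F(N,S,\,2\cdot10^9\lambda^3C)$ holds.

*Proof of Theorem 1 from Proposition 4.2.* Suppose $2\le N\le D$, and suppose $\mathsf G(N/K,C_1)$ holds with $C_1\ge K^3$. Start from $\mathsf F(N,1,JC_1)$ and apply the proposition $\lceil\lambda/\log J\rceil$ times. This gives $\mathsf F(N,N,\Lambda C_1)$ with $\Lambda=2^{O(\sqrt{\lambda\log\lambda})}$.

If $m(Y,A)\le N$, take $z=A$, $\rho=1$ and an optimal $\mu$. We obtain a chain of length at least $m(Y,A)/(\Lambda C_1)$. If $m(Y,A)>N$, first delete nodes one at a time until $m(Y,A)\le N$. Each deletion costs at most $1$, so at least $N/2$ remains. Therefore
$$\mathsf G(N/K,C_1)\ \Longrightarrow\ \mathsf G(N,2\Lambda C_1).$$

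For $N\le K$, a single rung proves $\mathsf G(N,K^3)$. Iterating at most $\lambda/\log K$ times gives $\mathsf G(D,C^*)$, where
$$C^*\le K^3(2\Lambda)^{\lambda/\log K}=2^{O(\lambda^{3/4}(\log\lambda)^{1/4})}.$$
The full tree has $m=D$, so $2k+1\ge D/C^*$. For large $D$ this implies $2k+1\ge\sqrt D$, and hence $\lambda=O(\log k)$. Substituting this into $D\le(2k+1)C^*$ proves the theorem. ∎

## 5. Proof of Proposition 4.2

Let $(Y_*,A_*,\mu_*,z,\rho)$ be an instance of the statement $\mathsf F(N,S,\cdot)$, and put $M_*=M_{\mu_*}(A_*)$. By deleting elements of $z$ at random, we may assume
$$\Pr(x\in z)=\rho\qquad\text{for every }x\in A_*.$$
All rungs in this section lie in $A_*\times Y_*$. Every chain $U$ satisfies $\mathbb E\ell(U[z])=\rho|U|$.

### 5.1. Removing concentration on small sets

**Lemma 5.1.** Either the required set $U$ exists, or there is $A^\circ\subseteq A_*$ with $M_{\mu_*}(A^\circ)\ge\frac34M_*$ and the following property. For every distribution $\nu$ on $Y_*$ and every $B\subseteq A^\circ$ with $M_\nu(B)\le N/K$,
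$$\mathbb E\bigl[M_\nu(B\cap z)\,\mathbf 1\{M_\nu(B\cap z)>S/J\}\bigr]\le\tfrac12\rho M_\nu(B).\tag{3}$$

*Proof.* Put $\theta=S/(128JC_1)$. Call $U$ *efficient* if
$$\mathbb E\bigl[\ell(U[z])\,\mathbf 1\{\ell(U[z])\ge\theta\}\bigr]\ge\rho|U|/16.$$
The empty set is efficient. Let $U_0$ be an inclusion-maximal efficient set, and let $\Omega_0$ be the event $\ell(U_0[z])\ge\theta$.

If $\Pr(\Omega_0)\ge\rho M_*/(16S)$, then $\mathbb E\ell(U_0[z])\ge\rho M_*/(2048JC_1)$. Together with efficiency, this shows that $U_0$ is the required set.

Otherwise $\mathbb E[M_{\mu_*}(z)\mathbf 1_{\Omega_0}]\le\rho M_*/16$. The set
$$A^\circ=\{x\in A_*:\Pr(x\in z,\ \Omega_0)\le\rho/4\}$$
then satisfies $M_{\mu_*}(A^\circ)\ge\frac34M_*$.

Suppose (3) fails for some $\nu$ and $B$. Let $\Omega$ be the event that $M_\nu(B\cap z)>S/J$ and $\Omega_0$ does not occur. Since $B\subseteq A^\circ$,
$$\mathbb E[M_\nu(B\cap z)\mathbf 1_\Omega]>\rho M_\nu(B)/4.$$
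Hence $B'=\{x\in B:\Pr(x\in z,\ \Omega)\ge\rho/8\}$ has $M_\nu(B')>M_\nu(B)/8$. By $\mathsf G(N/K,C_1)$, there is a nonempty chain $U\subseteq B'\times Y_*$ with $|U|\ge M_\nu(B)/(8C_1)$.

We have $\mathbb E[\ell(U[z])\mathbf 1_\Omega]\ge\rho|U|/8$. Markov's inequality gives $\Pr(\Omega)\le\rho M_\nu(B)J/S$, so $\theta\Pr(\Omega)\le\rho|U|/16$. Therefore
$$\mathbb E\bigl[\ell(U[z])\,\mathbf 1\{\ell(U[z])\ge\theta\}\,\mathbf 1_\Omega\bigr]\ge\rho|U|/16>0.$$
The events $\Omega$ and $\Omega_0$ are disjoint. It follows that $U_0\cup U$ is efficient and that $U\not\subseteq U_0$. This contradicts maximality. ∎

From now on, assume the second alternative. Define
$$\operatorname{val}(U)=\frac1\rho\,\mathbb E_z\ell(U[z])-\frac{|U|}{16C}.$$
A chain has $\operatorname{val}(U)\ge|U|/2$, and
$$U\prec U'\quad\Longrightarrow\quad\operatorname{val}(U\cup U')\ge\operatorname{val}(U)+\operatorname{val}(U').\tag{4}$$
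We may also assume the following.

- **(A1)** Every $U$ with $\operatorname{val}(U)\ge0$ has $|U|<D$.
- **(A2)** Every chain has length less than $N/K^3$.

Indeed, a set violating (A1) satisfies (2) with constant $16C$. A chain violating (A2) satisfies (2) with constant $K^3\le C$.

### 5.2. Choosing rungs before their nodes are selected

**Lemma 5.2.** Let $\nu$ be a distribution on $Y_*$. Let $B\subseteq A^\circ$ be a random set with $M_\nu(B)\le N/K$ always, and suppose $s=\mathbb EM_\nu(B)\ge1/4$. There is a random set $U\subseteq A^\circ\times\operatorname{supp}\nu$, independent of $B$, such that $|U|\le D$ and
$$\mathbb E|U[B]|\le s,\qquad\mathbb E\operatorname{val}(U[B])\ge\frac{s}{256C\lambda}.$$

*Proof.* Take $B$ independent of $z$, and put $p(x)=\Pr(x\in B)$. Thus $s=\sum_xp(x)a_\nu(x)$. Let $\zeta=B\cap z$ if $M_\nu(B\cap z)\le S/J$, and let $\zeta=\emptyset$ otherwise.

By (3), $\mathbb EM_\nu(\zeta)\ge\rho s/2$. Also $\Pr(x\in\zeta)\le\rho p(x)$. So the nodes with $\Pr(x\in\zeta)\ge\rho p(x)/4$ contribute at least $s/4$ to the sum defining $s$.

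Discard those with $p(x)<s/(8D)$, which contribute at most $s/8$. The others fall into at most $2\lambda$ dyadic ranges of $p$. Hence there are $A'\subseteq A^\circ$ and $q>0$ such that $2qM_\nu(A')\ge s/(16\lambda)$ and
$$q\le p(x)\le2q,\qquad\Pr(x\in\zeta)\ge\rho q/4\qquad(x\in A').$$

Apply $\mathsf F(N,S/J,C)$ to $\operatorname{supp}\nu$, $A'$, $\nu$ and $\zeta\cap A'$, with density parameter $\rho q/4$. Let $U'$ be the resulting set, with $|U'|\le D$. Put
$$w=2q\max\{|U'|,M_\nu(A')\}\ge s/(16\lambda).$$
Then $\mathbb E|U'[B]|\le w$ and $\mathbb E\ell(U'[B\cap z])\ge\rho w/(8C)$. Thus $\mathbb E\operatorname{val}(U'[B])\ge w/(16C)$.

Let $U=U'$ with probability $s/(16\lambda w)$, and let $U=\emptyset$ otherwise. ∎

From here on, $z$ appears only through $\operatorname{val}$.

### 5.3. The main claim

Define
$$V(Y,A)=\max_{U\subseteq A\times Y}\operatorname{val}(U),\qquad f(t)=2t-\frac{t^2}{2N},\qquad\kappa=\frac1{10^9C\lambda^3}.$$
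On $[0,N]$, the function $f$ is increasing and 2-Lipschitz, and $f(t)\ge t$. It satisfies $f(s)+f(t)=f(s+t)+st/N$.

**Claim.** For all $Y\subseteq Y_*$ and $A\subseteq A^\circ$, we have $V(Y,A)\ge\kappa f(m(Y,A))$.

Applied to $(Y_*,A^\circ)$, the claim gives a set $U$ with
$$\frac1\rho\,\mathbb E\ell(U[z])\ge\frac{|U|}{16C}+\frac34\kappa M_*.$$
This proves the proposition, so it remains to prove the claim.

Suppose the claim fails, and choose a counterexample $(Y,A)$ with $|Y|$ minimal. Put $m=m(Y,A)$. We have $m\ge1$, since the empty set handles $m=0$ and a single rung handles $0<m<1$.

Take $Q$ and $h$ from Lemma 2.3. By (A2),
$$1\le h<N/K^3.\tag{5}$$
Put $\eta=N/(100K^2)$. By (5), $\eta\ge16$.

The next lemma is the analogue of the merging step in Section 3. Two nearly constant families of large mass must colour each other almost monochromatically, and with the same colour.

**Lemma 5.3.** Let $\nu,\nu'$ be distributions supported on proper subsets of $Y$, and let $g,g'$ be leaves. Suppose that $M_\nu(A),M_{\nu'}(A)\ge m-\eta$ and
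$$\mathbb E_{y\sim\nu}M_{\nu'}(A\cap[y\ne g])\le D^{-6},\qquad\mathbb E_{y'\sim\nu'}M_\nu(A\cap[y'\ne g'])\le D^{-6}.$$
Then, for some $b\in\{0,1\}$,
$$M_{\nu'}(A\cap[g\ne b])\le N/K\quad\text{and}\quad M_\nu(A\cap[g'\ne b])\le N/K.\tag{6}$$

*Proof.* Put $\alpha_b=M_{\nu'}(A\cap[g=b])$ and $\beta_b=M_\nu(A\cap[g'=b])$. Define
$$Y'=\{y'\in\operatorname{supp}\nu':M_\nu(A\cap[y'\ne g'])\le D^{-3}\},$$
$$A'=\{x\in A:\Pr_{y\sim\nu}(y(x)=0)\le D^{-3}\}.$$
Markov's inequality gives $\nu'(Y')\ge1-D^{-3}$ and $M_{\nu'}(A')\ge\alpha_1-D^{-3}$. So $m(Y',A')\ge\alpha_1-2$ by (1). Choose $U\subseteq A'\times Y'$ attaining $V(Y',A')$. By (A1), $|U|<D$.

Let $Y''$ consist of the leaves in $\operatorname{supp}\nu$ that equal $1$ on all nodes of $U$. Let $A''$ consist of the nodes of $A$ on which all leaves of $U$ equal $0$. Then $\nu(Y'')\ge1-D^{-2}$ and $M_\nu(A'')\ge\beta_0-D^{-2}$. So $m(Y'',A'')\ge\beta_0-2$ by (1).

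We have $U\prec A''\times Y''$. By (4) and the minimality of $Y$,
$$\kappa f(m)>V(Y,A)\ge V(Y',A')+V(Y'',A'')\ge\kappa\bigl(f(\alpha_1)+f(\beta_0)-8\bigr).$$
Exchanging the two distributions gives a second inequality. Together they say
$$f(\alpha_b)+f(\beta_{1-b})<f(m)+8\qquad(b=0,1).\tag{7}$$

Both $\alpha_0+\alpha_1$ and $\beta_0+\beta_1$ lie in $[m-\eta,m]$. Adding the two inequalities in (7) therefore gives
$$\alpha_0\alpha_1<N(4\eta+16)\le5\eta N.$$
Choose $b$ with $\alpha_{1-b}\le\alpha_b$. Then $\alpha_{1-b}<N/(4K)$. By (7),
$$\beta_{1-b}\le f(\beta_{1-b})<8+2(m-\alpha_b)\le8+2\eta+2\alpha_{1-b}\le N/K.$$
This proves (6). ∎

### 5.4. A random process

We will gain value $\Omega(h/(C\lambda^2))$ while losing only $O(\lambda h)$ mass.

Choose an optimal distribution on each $Q$-fibre of $Y$, and let $\mu_0$ be their uniform mixture. Draw a hidden leaf $y\sim\mu_0$. Its restriction to $Q$ is uniform, and Lemmas 2.2 and 2.3 give $M_{\mu_0}(A)\ge m-Rh$.

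The process has at most
$$T=\lceil h/(3000\lambda)\rceil\le h$$
steps. Let $\Pi_t$ be the public history after $t$ steps, and let $\mu_t$ be the conditional law of $y$ given $\Pi_t$. The history also determines a set $A_t\subseteq A$, starting with $A_0=A$. All nonrandom choices below are made by fixed rules depending only on public information.

**Cells.** At time $t$, apply Lemma 2.1 to $a_{\mu_t}\mathbf 1_A$ with $\delta=D^{-7}$. Add the resulting nodes to $Z_{t-1}$ to form $Z_t$, starting with $Z_{-1}=Q$. Then $Z_t\subseteq A$, and $|Z_t|\le D^{10}$ by (5).

Call the $Z_t$-fibres of $\operatorname{supp}\mu_t$ *cells*. For each cell $c$, let $\nu_c$ be $\mu_t$ conditioned on $c$, and fix a representative $g_c\in c$.

Below, $c$ denotes the cell containing $y$. It is not announced. The symbol $c'$ denotes an independent copy of $c$, conditional on $\Pi_t$. For any fixed leaves $g,g'$ in a common cell, Lemma 2.2 gives
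$$\mathbb E\bigl[M_{\nu_c}(A\cap[g\ne g'])\mid\Pi_t\bigr]\le M_{\mu_t}(A\cap[g\ne g'])\le D^{-7}.\tag{8}$$

Call $(c,c')$ a *$b$-pair* if (6) holds for $(\nu,\nu',g,g')=(\nu_c,\nu_{c'},g_c,g_{c'})$. This relation is symmetric. Define
$$s_b=\mathbb E\bigl[\mathbf 1\{(c,c')\text{ is a }b\text{-pair}\}\,M_{\nu_{c'}}(A_t\cap[g_c\ne b])\ \big|\ \Pi_t\bigr].$$

**Stopping rule.** Stop if $t=T$, or if both $s_0$ and $s_1$ are less than $1$. Let $\tau$ be the stopping time, and put $\Pi_t=\Pi_\tau$ for $t>\tau$.

**A step.** If the process has not stopped, choose $b$ with $s=s_b\ge1$ and do the following.

1. Draw $c'$ publicly. If $(c,c')$ is a $b$-pair, put $B=A_t\cap[g_c\ne b]\cap[y\ne b]$. Otherwise put $B=\emptyset$. The set $B$ is not announced. It always satisfies $M_{\nu_{c'}}(B)\le N/K$.
2. Put $s(c')=\mathbb E[M_{\nu_{c'}}(B)\mid\Pi_t,c']$. If $s(c')\ge1/4$, draw $U$ publicly using Lemma 5.2, applied to $\nu_{c'}$ and the conditional law of $B$. Otherwise put $U=\emptyset$.
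3. Toss a public coin with success probability $1/s$. The step is *accepted* if the coin succeeds and $(c,c')$ is a $b$-pair. Announce whether it is accepted.
4. If it is accepted, announce $W_t=U[B]$, and let $E_t$ be the set of nodes of $A_t$ on which some leaf of $U$ differs from $b$. Otherwise put $W_t=E_t=\emptyset$. Set $A_{t+1}=A_t\setminus E_t$.

Given $\Pi_t$, the three public draws are jointly independent of $y$.

Every leaf in $\operatorname{supp}\mu_{t+1}$ equals $1-b$ on the nodes of $W_t$. Every leaf of $W_t$ equals $b$ on $A_{t+1}$. Thus $W_t$ precedes $A_{t+1}\times\operatorname{supp}\mu_{t+1}$ when $b=0$, and follows it when $b=1$. Since $W_t\subseteq A_t\times\operatorname{supp}\mu_t$, (4) gives
$$V(\operatorname{supp}\mu_t,A_t)\ge\operatorname{val}(W_t)+V(\operatorname{supp}\mu_{t+1},A_{t+1}).\tag{9}$$

**Estimates for one step.** Condition on a history $\Pi_t$ with $t<\tau$. By (8), we have $s-D^{-7}\le\mathbb Es(c')\le s$. Lemma 5.2 then gives
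$$\mathbb E|W_t|\le1,\qquad\mathbb E\operatorname{val}(W_t)\ge\frac1s\cdot\frac{s-D^{-7}-1/4}{256C\lambda}\ge\frac1{512C\lambda}.\tag{10}$$

The set $E_t$ is covered by $A_t\cap[g_{c'}\ne b]$ and the sets $A\cap[g\ne g_{c'}]$, where $g$ ranges over the at most $D$ leaves of $U$. By symmetry of $b$-pairs, the first set contributes expected $\nu_c$-mass $(1/s)\cdot s=1$ on accepted steps. The other sets are independent of $c$, so (8) applies to them. Hence
$$\mathbb EM_{\nu_c}(E_t)\le1+D^{-6}\le2.\tag{11}$$

The announcement consists of one bit and a subset of $U$. Encode the subset as a list followed by an end symbol. By (10), the information revealed about $y$ in this step is at most
$$1+(\mathbb E|W_t|+1)\log(D+1)\le3\lambda.\tag{12}$$

**Total loss of mass.** From now on, $c$ is the cell of $y$ at time $\tau$. By (12), $I(y;\Pi_\tau)\le3\lambda T\le Rh$. Therefore $\mathbb EM_{\mu_\tau}(A)\ge m-2Rh$. Apply property 2 of Lemma 2.3 to $\mu_\tau$ and $Z_\tau$, and average over histories. This gives
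$$\mathbb E\bigl[m-M_{\nu_c}(A)\bigr]\le6Rh.\tag{13}$$
Thus we pay for passing to a cell only once during the whole process.

For $t<\tau$, condition on $\Pi_t$, the cell $c_t$ of $y$ at time $t$, and the public draws of that step. These data determine $E_t$, and the conditional law of $y$ is $\nu_{c_t}$. The final data $(\Pi_\tau,c)$ refine them, because $Z_t\subseteq Z_\tau$. By Lemma 2.2, the conditional expectation of $M_{\nu_c}(E_t)$ is at most $M_{\nu_{c_t}}(E_t)$. Summing (11) and using (13), we get
$$\mathbb E\bigl[m-M_{\nu_c}(A_\tau)\bigr]\le6Rh+2h.\tag{14}$$

The cell $c$ is a proper subset of $Y$, since its leaves agree on the nonempty shattered set $Q$. By minimality, every $A'\subseteq A$ satisfies
$$V(c,A')\ge\kappa f(m)-2\kappa\bigl(m-M_{\nu_c}(A')\bigr).\tag{15}$$

### 5.5. First case: $\Pr(\tau=T)\ge1/2$

Iterating (9) gives $V(Y,A)\ge\sum_{t<\tau}\operatorname{val}(W_t)+V(c,A_\tau)$. Take expectations, and use (10), (14), (15) and $\mathbb E\tau\ge T/2$. We obtain
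$$V(Y,A)\ge\kappa f(m)-14\kappa Rh+\frac{h}{1024\cdot3000\,C\lambda^2}\ge\kappa f(m).$$
The last inequality holds because $14\cdot22\cdot1024\cdot3000<10^9$. This contradicts the choice of $(Y,A)$.

### 5.6. Second case: $\Pr(\tau<T)>1/2$

We now discard the sets $W_t$ and instead build a chain on $Q$.

Given $\Pi_\tau$, draw $y'\sim\mu_\tau$ independently of $y$, and let $c'$ be its cell. Call $y$ and $y'$ *$b$-compatible* if
$$M_{\nu_c}(A_\tau\cap[y'\ne b])\le2\lambda\quad\text{and}\quad M_{\nu_{c'}}(A_\tau\cap[y\ne b])\le2\lambda.$$
This relation is symmetric. We claim that
$$\Pr(\tau<T\text{ and }y,y'\text{ are not }b\text{-compatible for either }b)=o(1).\tag{16}$$

To see this, apply Markov's inequality to each of the following events. Each bound also holds with the two leaves exchanged.

- By (13) and (5), the event $M_{\nu_c}(A)<m-\eta$ has probability at most $6Rh/\eta\le600R/K=o(1)$.
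- By (8), the event $\mathbb E_{g\sim\nu_c}M_{\nu_{c'}}(A\cap[g\ne g_c])>D^{-6}$ has probability at most $1/D$.
- By (8), the event $M_{\nu_{c'}}(A\cap[y\ne g_c])>1$ has probability at most $D^{-7}$.
- For each $b$, consider the event that $\tau<T$, that $(c,c')$ is a $b$-pair, and that $M_{\nu_{c'}}(A_\tau\cap[g_c\ne b])>\lambda$. By the stopping rule, it has probability at most $1/\lambda$.

Outside the first two kinds of event, Lemma 5.3 shows that $(c,c')$ is a $b$-pair for some $b$. If $\tau<T$ and the last two kinds also fail, then $y$ and $y'$ are $b$-compatible. This proves (16).

Next we choose, for each outcome, a bit $b$ and a possibly empty chain $W$ of length at most $h$. Its nodes will lie in $Q\cap[y=1-b]$, its leaves will be $b$-compatible with $y$, and it will satisfy
$$\mathbb E|W|\ge\frac{h}{15000\lambda}.\tag{17}$$
On outcomes not specified below, take $W=\emptyset$.

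*Suppose $T=1$.* Then $h\le3000\lambda$. The decision to stop at time $0$ is deterministic, so $\tau=0$ always. Fix $x\in Q$. With probability $1/2-o(1)$, the leaves $y,y'$ differ at $x$ and are $b$-compatible for some $b$.

In each such pair, one of the two leaves equals $1-b$ at $x$. By symmetry, with probability at least $1/5$ there is a $b$ such that the pair is $b$-compatible and $y(x)=1-b$. On this event take $W=\{(x,y')\}$. This gives (17).

*Suppose $T\ge2$.* Then $h>3000\lambda$. Let $\Delta\ge0$ be $h$ minus the entropy of the restriction to $Q$ under $\mu_\tau$. By (12),
$$\mathbb E[\Delta\,\mathbf 1_{\tau<T}]\le I(y;\Pi_{T-1})\le3\lambda(T-1)\le h/1000.$$
So the event that $\tau<T$ and $\Delta>h/100$ has probability at most $1/10$.

Since $y|_Q$ is uniform, it has at least $h/3$ zeros and at least $h/3$ ones with probability $1-o(1)$. Combining these facts with (16), we find that with probability at least $1/3$ the pair $(\Pi_\tau,y)$ has all of the following properties:

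- $\Delta\le h/100$;
- for some $b$, the set $G$ of leaves $b$-compatible with $y$ has $\mu_\tau(G)\ge1/4$;
- for this $b$, the set $Q'=Q\cap[y=1-b]$ has size $q\ge h/3$.

Let $P$ be the number of patterns of $G$ on $Q'$. Conditioning on membership in $G$ bounds the entropy on $Q$:
$$h-\Delta\le1+\mu_\tau(G)(h-q+\log P)+(1-\mu_\tau(G))h.$$
Thus $\log P\ge q-4(1+\Delta)\ge h/4$. By Sauer–Shelah, $G$ shatters a subset of $Q'$ of size at least $h/(4\lambda)$. Let $W$ be the corresponding chain. This again gives (17).

In either situation, let $A'$ consist of the nodes of $A_\tau$ on which every leaf of $W$ equals $b$. Compatibility gives
$$M_{\nu_c}(A')\ge M_{\nu_c}(A_\tau)-2\lambda h.$$
All leaves of $c$ agree with $y$ on $Q$, so they equal $1-b$ on the nodes of $W$. Hence $W$ precedes $A'\times c$ if $b=0$, and follows it if $b=1$. By (4),
$$V(Y,A)\ge|W|/2+V(c,A').$$
Take expectations, using (14), (15), (17) and $6R+2+2\lambda\le7R$. We obtain
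$$V(Y,A)\ge\kappa f(m)-14\kappa Rh+\frac{h}{30000\lambda}\ge\kappa f(m).$$
This is again a contradiction. The claim follows, and with it Proposition 4.2 and Theorem 1. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* Reversing a ladder shows that a class and its dual have the same threshold dimension. Binary search in a ladder of length $2^{d^*+1}$ gives a shattered tree of depth $d^*+1$. So $\operatorname{tdim}(\mathcal H)<2^{d^*+1}$, and Theorem 1 gives, for $d^*\ge2$,
$$\operatorname{Ldim}(\mathcal H)\le2^{\,d^*+O((d^*)^{3/4}(\log d^*)^{1/4})}.$$
As noted in [HL], the class of all functions on $2^d$ points has Littlestone dimension $2^d$ and dual Littlestone dimension $d$. ∎

*Proof of Corollary 4.* We use the standard tree of types, as in [MS]. Place a vertex at the root, divide the remaining vertices into its neighbours and non-neighbours, and recurse. Suppose the resulting tree has $t$ levels. On a longest path, each vertex is adjacent to all later vertices or to none. So there is a clique or independent set of size at least $t/2$.

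If the graph has Littlestone dimension $d$, this tree contains no rooted subdivision of the complete binary tree of depth $d+1$. Let $n(t,d)$ be the largest size of such a tree with at most $t$ levels. Then
$$n(t,d)\le1+n(t-1,d)+n(t-1,d-1),\qquad n(0,d)=n(t,-1)=0.$$
Induction gives $n(t,d)\le t^{d+1}$. Hence $t\ge n^{1/(d+1)}$, and Theorem 1 gives the first assertion.

For the second, fix $s\ge4$ and take the random graph $G(n,n^{-3/s})$. The expected number of copies of $K_{s,s}$ is at most $n^{-s}$. With high probability, the graph is therefore $K_{s,s}$-free, and the usual first-moment bound gives independence number $O(n^{3/s}\log n)$. Its clique number and threshold dimension are then both less than $2s$. Taking $s=\lfloor k/2\rfloor$ shows that any valid exponent is $O(1/k)$. ∎
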